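# Tight kernel lower bounds by counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kernel lower bounds proved by composition determine an exponent but lose a factor $k^{\varepsilon}$. We give a method without this loss. If instances of a problem can store any of $N$ tables and look up an entry at a hidden address, then no polynomial-time compression has fewer than $N$ outputs, unless $\mathsf{coNP}\subseteq\mathsf{AM}$. Barring this collapse, we deduce the following.

- Non-redundancy is a lower bound on kernel size for every NP-hard Boolean constraint satisfaction problem.
- Feedback Vertex Set needs $\Omega(k^2\log k)$ bits, so it has no kernel with $O(k)$ vertices.
- Vertex Cover on $n$ vertices cannot be compressed to $(1-\varepsilon)n^2/2$ bits.
- The coloring kernels of Jansen–Pieterse and Haviv–Rabinovich are optimal, including their logarithmic factors.
- $H$-Coloring needs $\Omega(n^2)$ bits for every loopless non-bipartite graph $H$.

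## 1. Introduction

A *compression* of a parameterized problem is a deterministic polynomial-time map $K$ from instances to binary strings such that instances with the same image have the same answer. Every kernel is a compression. We say that $K$ has *size $f$* if, for all large $k$, it maps instances of parameter at most $k$ to strings of length at most $f(k)$. A problem *needs $\Omega(f)$ bits* if, for some $c>0$, it has no compression of size $cf$. Logarithms are to base 2.

### Previous results

The lower bounds in this subsection assume $\mathsf{NP}\not\subseteq\mathsf{coNP/poly}$ and hold for every $\varepsilon>0$.

**Satisfiability and covering.** Building on [BDFH, FS], Dell and van Melkebeek [DvM] excluded size $O(n^{d-\varepsilon})$ for $d$-SAT with $d\ge3$. They also excluded size $O(k^{2-\varepsilon})$ for Vertex Cover and Feedback Vertex Set. The latter has kernels with $O(k^2)$ vertices and edges, hence $O(k^2\log k)$ bits [Tho, Iwa]. A graph on $O(k)$ vertices can hold $k^2$ bits, so these bounds leave open whether it has a linear-vertex kernel. Vertex counts can be far smaller than kernel sizes: a near-linear element kernel for $d$-Hitting Set was found recently [HS].

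**Coloring.** Fix $q\ge3$, and parameterize $q$-Coloring by the size $k$ of a given vertex set $X$.

- If $G-X$ is edgeless, there is a kernel of size $O(k^{q-1}\log k)$ [JP], and size $O(k^{q-1-\varepsilon})$ is excluded [JK, JP].
- If $G-X$ has maximum degree at most one, Haviv and Rabinovich [HR] gave a kernel of size $O(k^{2q-3}\log k)$, and size $O(k^{2q-3-\varepsilon})$ is excluded [Schk].

Haviv [Hav] extended these results to disjoint unions of cliques, again up to factors $k^{o(1)}$. On $n$-vertex graphs, size $O(n^{2-\varepsilon})$ is excluded for all NP-hard cases of List $H$-Coloring [CJOPR]. Without lists, it was excluded only for certain graphs $H$ [JP, BH].

**Constraint satisfaction.** Let $\Gamma$ be a finite set of relations on a finite domain $D$, with $|D|\ge2$. An instance of $\mathrm{CSP}(\Gamma)$ is *non-redundant* if no constraint is implied by the others. Let $\mathrm{NRD}(\Gamma,n)$ be the largest number of constraints in such an instance on $n$ variables [BCK].

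Kernel size and non-redundancy agree up to $n^{o(1)}$ for many languages [CJP, LW, Car, BGJLW], and their general relationship is an open question [Car, Hav]. The obstacle to a general lower bound is that a kernel may rewrite the instance arbitrarily. It need only preserve satisfiability.

### New results

We assume throughout that

$$\mathsf{coNP}\not\subseteq\mathsf{AM}.$$

This follows from the usual hypothesis, since $\mathsf{AM}\subseteq\mathsf{NP/poly}$. Its failure would collapse the polynomial hierarchy to the second level [BHZ]. Our main tool is the counting theorem of Section 2, from which we derive the five theorems below.

Let $N_\Gamma(n)$ be the number of different solution sets of $\Gamma$-instances on $n$ fixed variables. The subinstances of a non-redundant instance have different solution sets, and every instance is equivalent to a non-redundant one. Hence

$$\mathrm{NRD}(\Gamma,n)\le\log N_\Gamma(n)=O(\mathrm{NRD}(\Gamma,n)\log n).$$

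A *polymorphism* of $\Gamma$ is a map $D^r\to D$ that, applied coordinatewise, preserves each relation of $\Gamma$. Call $\Gamma$ a *projective core* if every polymorphism has the form $(x_1,\dots,x_r)\mapsto\sigma(x_i)$ for a permutation $\sigma$ of $D$. Every Boolean language is either a projective core or has a polynomial-time CSP [Post, Schf]. Disequality on $q\ge3$ elements is also a projective core [GL].

**Theorem A.** *If $\Gamma$ is a projective core, then $\mathrm{CSP}(\Gamma)$ on $n$ variables needs $\Omega(\log N_\Gamma(n))$ bits, and hence $\Omega(\mathrm{NRD}(\Gamma,n))$ bits. In particular, this holds for every NP-hard Boolean CSP.*

Thus, up to a constant factor, preserving satisfiability efficiently takes as many bits as recording the whole solution set. For example, $d$-SAT needs $\Omega(n^d)$ bits for $d\ge3$. The theorem applies even when the non-redundancy of $\Gamma$ is unknown, or is attained only by non-explicit instances.

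**Theorem B.** *Feedback Vertex Set needs $\Omega(k^2\log k)$ bits. It has no kernel with $o(k\sqrt{\log k})$ vertices, and none with $o(k^2)$ edges. For $\lambda\ge1$ and $0<\delta<1/(72\lambda^2)$, it has no kernel with $O(k^{1+\delta})$ vertices and output parameter at most $\lambda k$.*

**Theorem C.** *For every $\varepsilon>0$, Vertex Cover on $n$-vertex graphs has no compression of size $(1-\varepsilon)n^2/2$. The same therefore holds for Independent Set and Clique.*

So the adjacency matrix is optimal, including its leading constant.

**Theorem D.** *For $q\ge3$, $q$-Coloring parameterized by $k=|X|$ needs $\Omega(k^{q-1}\log k)$ bits when $G-X$ is edgeless. It needs $\Omega(k^{2q-3}\log k)$ bits when $G-X$ has maximum degree at most one.*

**Theorem E.** *For every loopless non-bipartite graph $H$, $H$-Coloring on $n$-vertex graphs needs $\Omega(n^2)$ bits.*

For all other $H$, the problem is in P. The bit bounds in Theorems B–E match the known upper bounds up to constant factors.

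### Sources of the ideas

Harnik and Naor [HN] built collision-resistant hash functions from one-way functions and a compression of SAT. Their key observation is that two tables with the same compression must agree at a cryptographically hidden index. We use this observation in the worst case, hiding the index in the unique solution of a circuit. Recovering a unique solution by excluding one value at a time is in the spirit of Sivakumar [Siv].

Theorem E needs a further structural lemma. Its proof uses the action of polymorphisms on Lovász's Hom complex, as does the proof of the Hell–Nešetřil theorem by Meyer and Opršal [MO].

## 2. The counting theorem

From now on $m$ ranges over powers of two, and $[m]=\{1,\dots,m\}$ is identified with $\{0,1\}^{\log m}$.

A *pointer* is a Boolean circuit of fan-in at most two with distinct output wires: one accept wire and $\ell$ address wires. Its size is its number of inputs and gates. It *points to* $a\in\{0,1\}^\ell$ if it accepts exactly one input and its address on that input is $a$. A pointer need not point anywhere.

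**Definition.** A *lookup scheme* for a problem $Q$, with capacity $N(m)$ and parameter bound $\kappa(m)$, specifies an address length $\ell=O(\log m)$ and a set of strings of length $\mathrm{poly}(m)$, called *tables*. The length $\ell$ is computable, and tables are recognizable, in time $\mathrm{poly}(m)$. We require the following.

1. **Embedding.** Given $m$, a table $T$, and a pointer $C$ of size at most $\sqrt m$ with $\ell$ address wires, one can construct in time $\mathrm{poly}(m)$ an instance $I(C,T)$ of $Q$ with parameter at most $\kappa(m)$.
2. **Separation.** There is a relation "$a$ separates $T$ and $T'$", verifiable in nondeterministic time $\mathrm{poly}(m)$. There are $N(m)$ tables, any two of which are separated by some address.
3. **Lookup.** If $C$ points to $a$, and $a$ separates $T$ and $T'$, then $I(C,T)$ and $I(C,T')$ have different answers.

The $N(m)$ tables need only exist. They need not be constructible.

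**Theorem 1 (counting theorem).** *Let $Q$ have such a scheme. Suppose a compression $K$ takes fewer than $N(m)$ values on the instances of parameter at most $\kappa(m)$, for all large $m$. Then $\mathsf{coNP}\subseteq\mathsf{AM}$.*

In particular, the theorem excludes size $f$ whenever $f(\kappa(m))+1\le\log N(m)$ for all large $m$.

**Proof.** We first give a nondeterministic polynomial-time algorithm that accepts every unsatisfiable circuit and accepts no circuit with exactly one satisfying input.

Let $\varphi$ be a circuit with $t$ inputs and size at most $s$, where we may take $s$ above any fixed constant. Let $m$ be the least power of two with $m\ge s^4$, and put $M=2^\ell=\mathrm{poly}(s)$. For $i\le t$ and an affine map $h:\mathbb F_2^i\to\mathbb F_2^\ell$, let $C_h$ be the pointer with accept output $\varphi(x)$ and address $h(x_1,\dots,x_i)$. Its size is $O(s\log s)\le\sqrt m$.

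The algorithm maintains a set $L$ of strings, initially containing only the empty string. For $i=1,\dots,t$, it replaces $L$ by $L\times\{0,1\}$ and then repeats the following while $|L|>M^2$.

- Guess an affine map $h:\mathbb F_2^i\to\mathbb F_2^\ell$, an address $a\in h(L)$, and tables $T,T'$.
- Verify that $a$ separates $T,T'$ and that $K(I(C_h,T))=K(I(C_h,T'))$. Reject if either verification fails.
- Delete from $L$ all $u$ with $h(u)=a$.

At the end it accepts if no member of $L$ satisfies $\varphi$. We always have $|L|\le2M^2$, and every repetition deletes a string. So the running time is polynomial.

*Valid guesses always exist.* Suppose $|L|>M^2$, and choose $h$ uniformly at random. Its values on $L$ are uniform and pairwise independent. The number of preimages in $L$ of a fixed address has mean $|L|/M$ and variance at most $|L|/M$. By Chebyshev's inequality, this number is zero with probability at most $M/|L|<1/M$. Hence some $h$ maps $L$ onto all $M$ addresses.

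Fix this $h$. By the pigeonhole principle, two of the $N(m)$ pairwise separated tables give the same value of $K(I(C_h,\cdot))$. Any address separating them completes a valid guess. In particular, every unsatisfiable $\varphi$ is accepted.

*A unique solution is never lost.* Suppose $x$ is the only satisfying input. Then $C_h$ points to $h(x_1,\dots,x_i)$. If the verifications succeed, the two instances have the same answer, so the lookup property gives $a\ne h(x_1,\dots,x_i)$. Thus the current prefix of $x$ always remains in $L$, and no computation accepts.

Finally we use the reduction of Valiant and Vazirani [VV]. It maps unsatisfiable circuits to unsatisfiable circuits. It maps a satisfiable circuit with $t$ inputs to a uniquely satisfiable one with probability $\Omega(1/t)$. Arthur runs it $O(t)$ times, and Merlin supplies an accepting computation of our algorithm for every resulting circuit. Merlin can always do so if the original circuit is unsatisfiable. Otherwise he can do so with probability at most $1/3$. So unsatisfiability is in $\mathsf{AM}$. ∎

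## 3. Vertex Cover and Feedback Vertex Set

We use the consistency graph of [FGLSS].

**Lemma 2.** *Fix $g$. From a pointer $C$ of size at most $\sqrt m$ with addresses in $[m]^g$, one can construct in time $\mathrm{poly}(m)$ a graph $S$ and an integer $b\le|V(S)|=gm+O(\sqrt m)$ with the following properties.*

- *$S$ contains disjoint copies $U_1,\dots,U_g$ of $[m]$, with no edges between different copies.*
- *Every vertex cover of $S$ has size at least $b$.*
- *If $C$ points to $(a_1,\dots,a_g)$, then $S$ has a vertex cover of size $b$. Every such cover omits from each $U_t$ exactly the vertex $a_t$.*

**Proof.** The vertices are partial assignments to wires, arranged in disjoint groups. Each gate has a group consisting of the assignments to its input and output wires that are consistent with the gate. One group has a single vertex, which assigns 1 to the accept wire. The group $U_t$ consists of all assignments to the $t$-th block of $\log m$ address wires.

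Join two vertices if they disagree on a wire. Let $b$ be the number of vertices minus the number of groups. Each group is a clique, so every cover has size at least $b$. The covers of size $b$ are the complements of the independent sets that meet every group. These independent sets are exactly the records of accepting computations of $C$. ∎

**Proof of Theorem C.** Fix $g>\max(1,1/\varepsilon)$. A table is a set of edges between different sets $U_t$ that avoids vertex 1 of each $U_t$. Let $I(C,T)=(S+T,b)$. If $C$ points to $(a_1,\dots,a_g)$, this is a yes-instance exactly when these $g$ vertices span no edge of $T$.

Say that an address separates two tables if its vertices span an edge in exactly one of them. If two tables differ on an edge, take its endpoints and vertex 1 of every other $U_t$. This address separates them. We obtain a scheme with $\kappa(m)=gm+O(\sqrt m)$ vertices and

$$\log N(m)=\binom g2(m-1)^2=\Bigl(1-\frac1g-o(1)\Bigr)\frac{\kappa(m)^2}{2}.$$

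Apply Theorem 1. ∎

**Proof of Theorem B.** The tables are the Latin squares $T:[m]^2\to[m]$. There are at least $(m!)^{2m}/m^{m^2}$ of them [vLW, Chapter 17]. An address $(i,j,l)$ separates $T,T'$ if exactly one of $T(i,j)$ and $T'(i,j)$ equals $l$. Any two distinct tables are separated, so

$$\log N(m)\ge(1-o(1))\,m^2\log m.$$

Take $S$ and $b$ from Lemma 2 with $g=3$. Form a graph $G$ by adding two kinds of vertices.

- For each edge of $S$, add a *tip* adjacent to its two endpoints.
- For each $(u,v)\in[m]^2$, add a *cell* adjacent to $u\in U_1$, $v\in U_2$ and $T(u,v)\in U_3$.

Let $I(C,T)=(G,b)$. Its parameter is at most $\kappa(m)=3m+O(\sqrt m)$.

Suppose $C$ points to $(i,j,l)$. Tips have degree two, so a tip in a feedback vertex set can be replaced by one of its neighbors. A feedback vertex set without tips contains a vertex cover of $S$. Hence $(G,b)$ is a yes-instance exactly when $G-Z$ is a forest for some vertex cover $Z$ of $S$ of size $b$.

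Such a cover $Z$ exists. For any such $Z$, the graph $S-Z$ is edgeless and each tip has degree at most one in $G-Z$. So a cycle of $G-Z$ can use only cells and the three vertices $i\in U_1$, $j\in U_2$, $l\in U_3$. Since $T$ is a Latin square, any two of these three vertices have exactly one common neighboring cell.

If $T(i,j)=l$, then one cell is adjacent to all three and every other cell has degree at most one. So $G-Z$ is a forest. Otherwise the three common neighbors are distinct, and there is a 6-cycle. Thus $I(C,T)$ is a yes-instance exactly when $T(i,j)=l$. Theorem 1 gives the bound $\Omega(k^2\log k)$.

In the output of a kernel we may delete isolated vertices, cap edge multiplicities at two, and cap the parameter at the number of vertices. An output with $n$ vertices then takes $O(n^2)$ bits, and one with $E$ edges takes $O(E\log E)$ bits. This excludes $o(k\sqrt{\log k})$ vertices and $o(k^2)$ edges.

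For the last assertion we use Iwata's kernel [Iwa, Section 3]. On parameter $k'$, it returns either "no" or an equivalent multigraph instance with at most $4k'^2$ edges. It never adds a vertex or increases the parameter. Apply it after the hypothetical kernel.

On instances of parameter at most $\kappa(m)$, the resulting multigraph can be written on a fixed vertex set of size $n=O(m^{1+\delta})$. It has at most $E=(36\lambda^2+o(1))m^2$ edges. The number of such multigraphs is at most

$$\binom{n^2+E}{E}\le\bigl(e(1+n^2/E)\bigr)^E\le2^{(72\lambda^2\delta+o(1))m^2\log m}.$$

The choices of the parameter and of the actual number of vertices contribute only a factor $\mathrm{poly}(m)$. Since $72\lambda^2\delta<1$, there are fewer than $N(m)$ outputs, and Theorem 1 applies. ∎

## 4. Constraint satisfaction

We use the following classical theorem [Gei, BKKR]. Every nonempty relation preserved by all polymorphisms of $\Gamma$ is definable by an existentially quantified conjunction of $\Gamma$-constraints and equalities. The next lemma is a standard consequence.

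**Lemma 3.** *Let $\Gamma$ be a projective core. Consider a system on $n$ variables with any number of $\Gamma$-constraints and $s\ge1$ extra constraints, each given by a nonempty relation on $D$ of bounded arity. In polynomial time one can construct an equisatisfiable $\Gamma$-instance on at most $n+O(s)$ variables. Variables that occur in no extra constraint are not merged and receive no new constraints.*

**Proof.** Add variables $w=(w_d)_{d\in D}$. Replace each extra constraint $R(y)$ by $R^*(w,y)$, where

$$R^*=\bigl\{\bigl((\sigma(d))_{d\in D},\,\sigma(u)\bigr):\sigma\in\mathrm{Aut}(\Gamma),\ u\in R\bigr\}.$$

A solution of the old system extends by setting $w_d=d$. Conversely, in a solution of the new system, $w$ determines a single automorphism $\sigma$. Applying $\sigma^{-1}$ gives a solution of the old system.

Every polymorphism is a projection followed by an automorphism, so it preserves $R^*$. Replace each $R^*$-constraint by its definition, which has constant size. Remove equalities by merging variables. ∎

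Fix two elements of $D$ to represent 0 and 1. A circuit can then be expressed with one extra constraint per input and per gate.

**Proof of Theorem A.** The tables are the sets of $\Gamma$-constraints on variables $y_1,\dots,y_m$. An address names one possible constraint $R(y_{i_1},\dots,y_{i_r})$, which takes $O(\log m)$ bits. Addresses that name no constraint separate nothing.

An address separates two tables if its constraint belongs to one of them and is violated by some solution of the other. That solution is a certificate, so the relation is verifiable nondeterministically. Any two tables with different solution sets are separated. The capacity is therefore $N_\Gamma(m)$.

To build $I(C,T)$, add to $T$ extra constraints stating that

> $C$ accepts its input, and $y$ violates the constraint named by the address.

This takes only $O(m)$ extra variables and constraints:

- The circuit takes $O(\sqrt m)$.
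- Each value $y_{i_j}$ is fetched by a binary tree of $m-1$ constraints, controlled by the bits of $i_j$. Each constraint says "$z=u$ if $\beta=0$, and $z=u'$ if $\beta=1$".
- One final constraint says that the fetched values violate the named relation.

The final constraint is nonempty. Indeed, some relation of $\Gamma$ is neither empty nor full, as otherwise every operation would be a polymorphism.

By Lemma 3 we obtain a $\Gamma$-instance on at most $\kappa(m)=O(m)$ variables. If $C$ points to $a$, this instance is satisfiable exactly when some solution of $T$ violates the constraint named by $a$. This gives the lookup property.

It remains to compare $N_\Gamma(\kappa(m))$ with $N_\Gamma(m)$. Let $r$ be the largest arity in $\Gamma$. Split $\kappa(m)$ variables into $O(1)$ blocks of size at most $m/r$. Every instance is a conjunction of $O(1)$ instances, one on each union of at most $r$ blocks. Each such union has at most $m$ variables, so

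$$\log N_\Gamma(\kappa(m))=O(\log N_\Gamma(m)).$$

Also $N_\Gamma(m)\to\infty$, as one sees by applying a relation that is neither empty nor full to disjoint tuples. For a small enough $c>0$ and all large $m$, we therefore have $c\log N_\Gamma(\kappa(m))+1\le\log N_\Gamma(m)$. Apply Theorem 1. ∎

Over larger domains, NP-hardness alone would not suffice. Take the 1-in-3 relation on $\{0,1\}$ together with $\{2,3\}^r\setminus\{(2,\dots,2)\}$. The non-redundancy is $\Omega(n^r)$. But an instance is unsatisfiable if some variable occurs in constraints of both kinds, and otherwise the second kind can be discarded. Keeping a basis of the linear equations expressed by the first kind leaves $O(n\log n)$ bits.

## 5. The logarithm in the coloring kernels

**Proof of Theorem D.** Let $p\ge2$, and let $U_1,\dots,U_p$ be copies of $[m]$. Suppose one vertex in each copy is *selected*. Color these sets as follows.

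- For $t\le p-2$, the selected vertex of $U_t$ gets color $t$.
- The selected vertices of $U_{p-1}$ and $U_p$ get color $p-1$.
- All unselected vertices get color $p$.

This coloring has the following property.

$(*)$ A tuple $(u_1,\dots,u_p)\in U_1\times\dots\times U_p$ carries all colors $1,\dots,p$ if and only if $u_1,\dots,u_{p-2}$ are selected and exactly one of $u_{p-1},u_p$ is selected.

For the **edgeless case**, take $p=q$ and put $d=q-1$.

For the **degree-one case**, take $p=q-1$ and put $d=2q-3$. Add further copies $W_1,\dots,W_{q-1}$ of $[m]$, each with one selected vertex. The selected vertex of $W_t$ gets color $t$, and the others get color $q$.

In both cases there are $d+1$ copies of $[m]$. An address $(\alpha,i,j)\in[m]^{d-1}\times[m]\times[m]$ specifies the selected vertices. Here $i\in U_{p-1}$, $j\in U_p$, and $\alpha$ refers to the remaining copies.

A table is a family $(\pi_\beta)_{\beta\in[m]^{d-1}}$ of permutations of $[m]$. The address $(\alpha,i,j)$ separates two tables if $\pi_\alpha(i)=j$ holds in exactly one of them. Any two distinct tables are separated, so

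$$\log N(m)=m^{d-1}\log(m!)=\Theta(m^d\log m).$$

For every $\beta$ and every $u\in[m]$, the tuple $(\beta,u,\pi_\beta(u))$ specifies one vertex in each copy. Attach a new *component* to these vertices.

- In the edgeless case, the component is a single vertex adjacent to all $q$ of them.
- In the degree-one case, it is an edge $vv'$. The vertex $v$ is adjacent to the $q-1$ specified vertices in the sets $U_t$. The vertex $v'$ is adjacent to the $q-1$ specified vertices in the sets $W_t$.

In the first case, the coloring fails to extend to the component exactly when its vertex sees all $q$ colors. In the second case, color $q$ is available for $v$, and some color is available for $v'$. So the coloring fails to extend exactly when both $v$ and $v'$ see all of $1,\dots,q-1$.

By $(*)$, failure in either case means that $\beta=\alpha$ and that exactly one of $u=i$ and $\pi_\alpha(u)=j$ holds. Since $\pi_\alpha$ is a permutation, the coloring extends to all components if and only if $\pi_\alpha(i)=j$.

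Now add extra constraints stating that $C$ accepts and that the copies are colored as its address prescribes. A binary decoder with $O(m)$ gates computes, for each vertex of a copy, whether it is selected. One more constraint per vertex fixes its color. So $O(m)$ extra constraints suffice.

Apply Lemma 3 to disequality on $[q]$ to obtain a graph. If it has a loop, output a fixed no-instance. Otherwise let $X$ consist of all vertices outside the attached components. Then $|X|=O(m)$, and deleting $X$ leaves a graph of the required kind. If $C$ points to $(\alpha,i,j)$, the graph is $q$-colorable exactly when $\pi_\alpha(i)=j$. Apply Theorem 1. ∎

## 6. Every non-bipartite target graph

$H$-Coloring asks for a homomorphism from the input graph to $H$. Replacing $H$ by its core does not change the problem. So we assume that every endomorphism of $H$ is an automorphism.

Write $\sim$ for adjacency. In the power $H^r$, two tuples are adjacent if they are adjacent in every coordinate. Let $\mathcal P$ be the set of homomorphisms $f:H^r\to H$, over all $r\ge1$, that satisfy $f(x,\dots,x)=x$. This set contains the projections and is closed under composition.

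**Lemma 4.** *There are a walk $a\sim b'\sim a'\sim b$ in $H$ and a choice of a coordinate $\xi(f)$ for every $f\in\mathcal P$ such that:*

1. *If $g(x_1,\dots,x_s)=f(x_{\pi(1)},\dots,x_{\pi(r)})$ for a map $\pi:[r]\to[s]$, then $\xi(g)=\pi(\xi(f))$.*
2. *If $f,g\in\mathcal P$ are binary and $\xi(f)=\xi(g)=1$, then $f(a,a')\not\sim g(b,b')$.*

**Proof.** Let $H_0$ be a non-bipartite component of $H$. Each power $H_0^r$ is connected and contains the constant tuples, so every $r$-ary $f\in\mathcal P$ maps it into $H_0$.

Let $G$ be the bipartite double cover of $H_0$. It has a left and a right copy of $V(H_0)$, with left $x$ joined to right $y$ when $x\sim y$. It is connected, because $H_0$ is connected and non-bipartite.

**Step 1: an action on homology.** Let $\mathcal X$ be the poset of pairs $(A,B)$ of nonempty subsets of $V(H_0)$ such that every vertex of $A$ is adjacent to every vertex of $B$. The order is coordinatewise inclusion. We identify a poset with its order complex. Products of posets then correspond to products of spaces, and pointwise comparable monotone maps are homotopic [Bjö].

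The minimal elements of $\mathcal X$ are the edges of $G$, and two edges sharing an endpoint have a common upper bound. So $\mathcal X$ is connected.

The automorphism $(A,B)\mapsto(B,A)$ fixes no element, since $H$ is loopless. It therefore preserves no nonempty chain, and so has no fixed point on the complex. By the Lefschetz fixed point theorem, $\mathcal X$ has nonzero rational homology in some positive degree. Let $p\ge1$ be the least such degree, and let $W$ be the rational homology group in that degree.

An $r$-ary $f\in\mathcal P$ induces a monotone map $\hat f:\mathcal X^r\to\mathcal X$,

$$\hat f\bigl((A_i,B_i)_{i\le r}\bigr)=\bigl(f(A_1\times\dots\times A_r),\ f(B_1\times\dots\times B_r)\bigr).$$

By the Künneth formula and the minimality of $p$, the degree-$p$ homology of $\mathcal X^r$ is $W^r$. So $\hat f$ induces a linear map

$$(w_1,\dots,w_r)\mapsto\sum_i\alpha_i^fw_i,\qquad\alpha_i^f\in\mathrm{End}(W).$$

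Here $\alpha_i^f$ is the map induced by $\hat f$ when all arguments except the $i$-th are fixed arbitrarily.

Projections induce projections. If $h=f(g_1,\dots,g_r)$, then $\hat h\le\hat f\circ(\hat g_1,\dots,\hat g_r)$ pointwise. Consequently

$$\alpha_j^h=\sum_i\alpha_i^f\alpha_j^{g_i},\qquad\sum_i\alpha_i^f=1.\tag{1}$$

The second identity follows from the first and $f(x,\dots,x)=x$.

**Step 2: the choice of $\xi$.** Let $\Sigma=\{\alpha_1^f:f\in\mathcal P\text{ binary}\}$, which is a finite set. By (1), it contains every $\alpha_i^f$: identify all arguments of $f$ except the $i$-th. The operations $f(y,x)$ and $f(g(x,y),y)$ show that $\Sigma$ is closed under $\alpha\mapsto1-\alpha$ and under products.

Each member of $\Sigma$ has finitely many distinct powers, so its complex eigenvalues are zero or have modulus one. Let $\mu$ be an eigenvalue of $\alpha\in\Sigma$. The observation applies to $\mu$, $1-\mu$ and $1-\mu^2$. If $\mu\notin\{0,1\}$, then $|\mu|=|1-\mu|=1$. This gives $\mu=e^{\pm i\pi/3}$ and $|1-\mu^2|=\sqrt3$, a contradiction.

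Thus all eigenvalues of $\alpha$ are 0 or 1, and $\nu=\alpha(1-\alpha)\in\Sigma$ is nilpotent. The unipotent map $1-\nu\in\Sigma$ has finite order. In characteristic zero it must then be the identity. So $\alpha^2=\alpha$ for every $\alpha\in\Sigma$.

For $\alpha,\beta\in\Sigma$, the elements $\alpha\beta(1-\alpha)$ and $(1-\alpha)\beta\alpha$ of $\Sigma$ have square zero. Being idempotent, they are zero. Hence $\alpha\beta=\alpha\beta\alpha=\beta\alpha$.

These commuting idempotents have a common eigenvector $w\ne0$, with eigenvalues in $\{0,1\}$. By (1), each $f\in\mathcal P$ has exactly one coordinate $i$ with $\alpha_i^fw=w$. Define $\xi(f)=i$. Assertion 1 follows, since in its setting $\alpha_j^g=\sum_{i:\pi(i)=j}\alpha_i^f$.

Let $\mathcal F$ be the set of binary $f\in\mathcal P$ with $\xi(f)=1$. It contains the first projection. If $f,h\in\mathcal F$, then $f(h(x,y),y)\in\mathcal F$ by (1).

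Suppose, for a contradiction, that assertion 2 fails for every walk $a\sim b'\sim a'\sim b$ in $H_0$.

**Step 3: for every such walk, a single $h\in\mathcal F$ satisfies $h(a,a')\sim h(b,b')$.** Write

$$\langle u,u'\rangle=\{f(u,u'):f\in\mathcal P\text{ binary}\}.$$

This set contains $u$ and $u'$ and is closed under $\mathcal P$. A common neighbor $z$ of $u$ and $u'$ is adjacent to all of it, because $f(u,u')\sim f(z,z)=z$.

Choose $h\in\mathcal F$ such that $a_0=h(a,a')$ and $b_0=h(b,b')$ minimize

$$|\langle a_0,a'\rangle|+|\langle b_0,b'\rangle|.$$

Then $a_0\sim b'\sim a'\sim b_0$ is again a walk. By our supposition, there are $f,g\in\mathcal F$ such that $a_1=f(a_0,a')$ is adjacent to $b_1=g(b_0,b')$.

Replacing $h$ by $f(h(x,y),y)$ replaces both sets in the displayed sum by subsets. By minimality, $\langle a_1,a'\rangle=\langle a_0,a'\rangle$. The same argument with $g$ gives $\langle b_1,b'\rangle=\langle b_0,b'\rangle$.

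Both $b_1$ and $b'$ are common neighbors of $a_1$ and $a'$, so both are adjacent to $a_0$. Hence $a_0$ is adjacent to all of $\langle b_1,b'\rangle$, including $b_0$. This proves the claim of Step 3.

**Step 4: the contradiction.** A side-preserving endomorphism of $G$ acts on $\mathcal X$ by taking images, and hence acts on $W$. Let $\mathcal E$ be the finite monoid of those that fix $w$. For $h\in\mathcal F$ and $a'\sim b'$, it contains the map that acts as $h(\cdot,a')$ on the left and as $h(\cdot,b')$ on the right. Indeed, this map induces $\alpha_1^h$.

Choose $\eta\in\mathcal E$ with the fewest vertices in its image. After replacing $\eta$ by a power, we may assume $\eta^2=\eta$. Its image induces a connected subgraph $R$ of $G$.

If $R$ were complete bipartite with sides $A,B$, the action of $\eta$ on $\mathcal X$ would lie pointwise below the constant $(A,B)$. It would then induce zero on $W$, although it fixes $w$.

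So $R$ is not complete bipartite. It therefore has a left vertex $a$ and a right vertex $b$ at distance three, joined by a path $a,b',a',b$. By Step 3, some $\theta\in\mathcal E$ maps $a$ and $b$ to adjacent vertices.

The map $\eta\theta\eta\in\mathcal E$ has image $\eta\theta(V(R))\subseteq V(R)$. By minimality, this image is all of $V(R)$. So $\eta\theta$ restricts to a bijective endomorphism of the finite graph $R$, which must be an automorphism. But it maps the non-adjacent pair $a,b$ to an edge. This contradiction proves the lemma. ∎

**Proof of Theorem E.** The tables are the sets $T\subseteq[m]^2$. An address separates two tables if it lies in their symmetric difference. The capacity is $2^{m^2}$.

Given $C$ and $T$, first form a Boolean system. It has $O(m)$ variables and $O(m)$ *local constraints*, each nonempty and of arity at most three. These state that $C$ accepts, and that $y_u=[u=i]$ and $y'_v=[v=j]$ for all $u,v\in[m]$, where $(i,j)$ is the address. Add the constraint $\neg(y_u\wedge y'_v)$ for every $(u,v)\in T$. If $C$ points to $(i,j)$, the system is satisfiable exactly when $(i,j)\notin T$.

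We translate this system into a graph, encoding true by 1 and false by 2. The first three steps are the standard long-code construction; see [BBKO].

1. Take a copy of $H^2$ for each variable. Take a copy of $H^r$ for each local constraint with $r$ satisfying assignments.
2. Suppose a variable has value $\pi(t)$ in the $t$-th satisfying assignment of a local constraint containing it. Identify each vertex $(x_1,x_2)$ of the variable's copy with the vertex $(x_{\pi(1)},\dots,x_{\pi(r)})$ of the constraint's copy.
3. Identify the diagonals of all copies with one copy of $H$.
4. For each $(u,v)\in T$, join the vertex $(a,a')$ in the copy of $y_u$ to the vertex $(b,b')$ in the copy of $y'_v$. Here $a,b',a',b$ is the walk from Lemma 4.

The graph has $O(m)$ vertices. We check that it maps to $H$ exactly when the system is satisfiable.

Given a satisfying assignment, map each copy by the projection that the assignment specifies. This respects all identifications. Each edge from step 4 maps to one of $ab'$, $a'b$ and $a'b'$, all of which are edges of $H$.

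Conversely, take a homomorphism to $H$. It restricts to an automorphism on the diagonal copy. After composing with the inverse of this automorphism, its restriction $f$ to any copy belongs to $\mathcal P$. Give each variable the value $\xi(f)$ of its copy. Assertion 1 of Lemma 4 shows that all local constraints hold. Assertion 2 shows that $y_u$ and $y'_v$ are not both true when $(u,v)\in T$.

Let $I(C,T)$ be this graph, or a fixed no-instance if the graph has a loop. This is a lookup scheme with $\kappa(m)=O(m)$, and Theorem 1 completes the proof. ∎

## 7. Scope and open questions

Our theorems concern deterministic compression. The $\varepsilon$-loss bounds of [DvM] also cover oracle communication protocols, which we do not treat.

Theorem A gives the lower-bound direction of the relation between kernel size and non-redundancy for projective cores. The other direction is Carbonnel's question [Car]: can one always kernelize to $O(\mathrm{NRD}(\Gamma,n))$ constraints? It remains open. By Theorem A, such a kernel would be optimal within a factor $O(\log n)$ for every NP-hard Boolean CSP.

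For Feedback Vertex Set, the numbers of bits and edges are now determined up to constant factors. For vertices, a gap remains between $k\sqrt{\log k}$ and $k^2$.

## References

- [BBKO] L. Barto, J. Bulín, A. Krokhin, J. Opršal. Algebraic approach to promise constraint satisfaction. *J. ACM*, 2021.
- [BCK] C. Bessiere, C. Carbonnel, G. Katsirelos. Chain length and CSPs learnable with few queries. *AAAI*, 2020.
- [BDFH] H. Bodlaender, R. Downey, M. Fellows, D. Hermelin. On problems without polynomial kernels. *JCSS*, 2009.
- [BGJLW] J. Brakensiek, V. Guruswami, B. Jansen, V. Lagerkvist, M. Wahlström. The richness of CSP non-redundancy. arXiv:2507.07942.
- [BH] Y. Berkman, I. Haviv. Kernelization for $H$-Coloring. arXiv:2507.13129.
- [BHZ] R. Boppana, J. Håstad, S. Zachos. Does co-NP have short interactive proofs? *Inf. Process. Lett.*, 1987.
- [Bjö] A. Björner. Topological methods. In *Handbook of Combinatorics*, 1995.
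- [BKKR] V. Bodnarchuk, L. Kaluzhnin, V. Kotov, B. Romov. Galois theory for Post algebras I, II. *Cybernetics*, 1969.
- [Car] C. Carbonnel. On redundancy in constraint satisfaction problems. *CP*, 2022.
- [CJOPR] H. Chen, B. Jansen, K. Okrasa, A. Pieterse, P. Rzążewski. Sparsification lower bounds for List $H$-Coloring. arXiv:2009.08353.
- [CJP] H. Chen, B. Jansen, A. Pieterse. Best-case and worst-case sparsifiability of Boolean CSPs. *Algorithmica*, 2020.
- [DvM] H. Dell, D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. *J. ACM*, 2014.
- [FGLSS] U. Feige, S. Goldwasser, L. Lovász, S. Safra, M. Szegedy. Interactive proofs and the hardness of approximating cliques. *J. ACM*, 1996.
- [FS] L. Fortnow, R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. *JCSS*, 2011.
- [Gei] D. Geiger. Closed systems of functions and predicates. *Pacific J. Math.*, 1968.
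- [GL] D. Greenwell, L. Lovász. Applications of product colouring. *Acta Math. Acad. Sci. Hungar.*, 1974.
- [Hav] I. Haviv. Kernelization bounds for constrained coloring. arXiv:2604.21531.
- [HN] D. Harnik, M. Naor. On the compressibility of NP instances and cryptographic applications. *SIAM J. Comput.*, 2010.
- [HR] I. Haviv, D. Rabinovich. A near-optimal kernel for a coloring problem. arXiv:2504.12281.
- [HS] A near-linear element-kernel for $d$-Hitting Set. arXiv:2609.06512.
- [Iwa] Y. Iwata. Linear-time kernelization for Feedback Vertex Set. arXiv:1608.01463.
- [JK] B. Jansen, S. Kratsch. Data reduction for graph coloring problems. *Inf. Comput.*, 2013.
- [JP] B. Jansen, A. Pieterse. Optimal data reduction for graph coloring using low-degree polynomials. *Algorithmica*, 2019.
- [LW] V. Lagerkvist, M. Wahlström. Sparsification of SAT and CSP problems via tractable extensions. *ACM Trans. Comput. Theory*, 2020.
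- [MO] S. Meyer, J. Opršal. A topological proof of the Hell–Nešetřil dichotomy. *SODA*, 2025.
- [Post] E. Post. *The Two-Valued Iterative Systems of Mathematical Logic*. Princeton, 1941.
- [Schf] T. Schaefer. The complexity of satisfiability problems. *STOC*, 1978.
- [Schk] M. Schalken. *Efficient Kernels for $q$-Coloring*. M.Sc. thesis, TU Eindhoven, 2020.
- [Siv] D. Sivakumar. On membership comparable sets. *JCSS*, 1999.
- [Tho] S. Thomassé. A $4k^2$ kernel for feedback vertex set. *ACM Trans. Algorithms*, 2010.
- [vLW] J. van Lint, R. Wilson. *A Course in Combinatorics*, 2nd ed. Cambridge, 2001.
- [VV] L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. *Theor. Comput. Sci.*, 1986.
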